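# Weakly hyperbolic equations with analytic or finitely degenerate coefficients in any dimension, and isometric embedding of nonpositively curved surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cauchy problem for $u_{tt}-a(t,x)\Delta u=f$ is locally $C^\infty$ well posed in every space dimension, provided $a\ge0$ is real analytic, or is smooth and vanishes to finite order in $t$. Nishitani proved the analytic case in one space dimension in 1980. Our theorem covers equations of any order whose characteristic roots separate at a common rate. For analytic equations in this class we find the necessary and sufficient condition on the lower order terms. As an application, a smooth surface of nonpositive curvature embeds smoothly and isometrically in $\mathbb R^3$ near every point where the curvature does not vanish to infinite order.

## 1. Introduction

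### 1.1. Previous results

The Cauchy problem for
$$u_{tt}-a(t,x)\Delta u=f,\qquad a\ge0,\quad x\in\mathbb R^n,\tag{1}$$
can be ill posed in $C^\infty$ when $a$ is smooth. In the example of Colombini and Spagnolo [CS], $a=a(t)$ oscillates infinitely often. The question is whether analyticity, or finite order of vanishing in $t$, restores well-posedness. The main known results are these.

- Oleinik [O] treated all dimensions under a one-sided bound on $\partial_ta$. Colombini, Jannelli and Spagnolo [CJS] treated analytic coefficients depending only on $t$.
- For $n=1$, Nishitani [N1] proved well-posedness for every analytic $a(t,x)$. He characterised the admissible lower order terms in [N2].
- For $n=1$ and smooth finitely degenerate $a$, Colombini, Nishitani, Orrù and Pernazza [CNOP] proved well-posedness under a condition on the discriminant of $a$. Other classes of degenerate equations are treated by Han, Hong and Lin [HHL2] and by Han [H]. Han and Liu [HL] treat degeneracy of low degree.
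- For higher order equations, there are results under root separation conditions when the principal part depends only on $t$ [CO, GR] or only on $x$ [ST, G].

To my knowledge, for $n\ge2$ both the general analytic case and the general finitely degenerate case of (1) have remained open.

Such equations also govern the local isometric embedding of surfaces with Gauss curvature $\mathcal K\le0$. Han, Hong and Lin [HHL1] obtained smooth embeddings under an additional nondegeneracy condition on $\nabla\mathcal K$. See [HK, CH] for related results. A recent preprint [OA] constructs a smooth metric, Euclidean to infinite order at a point, with no smooth local isometric immersion in $\mathbb R^3$.

### 1.2. New results

Let $S=[0,T]\times\mathbb R^n$, $D=-i\partial$ and $m\ge2$. Write $C_b^\infty$ for the smooth functions with all derivatives bounded. Consider
$$P=\sum_{j+|\alpha|\le m}c_{j\alpha}(t,x)D_t^jD_x^\alpha,\qquad c_{m0}=1,\quad c_{j\alpha}\in C_b^\infty(S).$$
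Let $\tau_1,\dots,\tau_m$ be the roots in $\tau$ of the principal symbol $p(t,x,\tau,\xi)$. For a compact interval $I$, put $\|h\|_I=\max_I|h|$ and $\|c\|_{I,x}=\|c(\cdot,x)\|_I$.

Let $0\le a\in C_b^\infty(S)$ and $\sigma=\sqrt a$. Our hypotheses involve constants $M\ge1$ and $N\ge2$, and are required for all $t,x,\xi$ and all $I\subset[0,T]$.

- **(R)** The roots are real, $|\tau_i|\le M\sigma|\xi|$, and $|\tau_i-\tau_k|\ge M^{-1}\sigma|\xi|$ for $i\ne k$.
- **(N)** $|\partial_t^Na|\le M\sum_{k<N}|\partial_t^ka|$.
- **(L)** $|I|^{m-j-|\alpha|}\|c_{j\alpha}\|_{I,x}\le M\|\sigma\|_{I,x}^{|\alpha|}$ whenever $j+|\alpha|<m$ and $\alpha\neq0$.
- **(D)** $|I|\,\|\partial_tc_{j\alpha}\|_{I,x}\le M\|\sigma\|_{I,x}^{|\alpha|}$ whenever $j+|\alpha|=m$ and $\alpha\ne0$.

Condition (L) is the Levi condition. Condition (D) will be automatic in all our applications.

Condition (N) holds on a compact set if, at each point, some $\partial_t^ka$ is nonzero. It also holds on compact sets for every analytic function. Indeed, the ring of analytic germs is Noetherian, so locally $\partial_t^Na=\sum_{k<N}b_k\partial_t^ka$ for some $N$. Differentiation gives such an identity for every larger $N$, and a finite covering gives (N).

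Put $X_k=\max_{j,\alpha}\|c_{j\alpha}\|_{C^k}\ge1$. Call a constant *structural* if it depends only on $m,n,N,M,T$ and on upper bounds for $\|a\|_{C^N}$ and $X_{k_0}$. Here $k_0=k_0(m,n)>m$ is fixed in Section 3.

**Theorem 1.** *Assume (R), (N), (L) and (D). For every $f\in C_b^\infty(S)$ and all Cauchy data in $C_b^\infty(\mathbb R^n)$ at $t=0$, the equation $Pu=f$ has a unique solution $u\in C_b^\infty(S)$. The propagation speed is bounded in terms of $m$, $M$ and $\sup a$. There is a structural $\ell$ such that, for zero Cauchy data,*
$$\|u\|_{C^k}\le C_k\big(\|f\|_{C^{k+\ell}}+X_{k+\ell}\|f\|_{C^0}\big),\qquad k\ge0.\tag{2}$$
*Here $C_k$ depends only on $k$ and the structural data.*

*Localisation.* Each hypothesis concerns one value of $x$ at a time. If the hypotheses hold only for $x$ in a closed ball, compose $a$ and the coefficients with a $C_b^\infty$ map of $\mathbb R^n$ into that ball which is the identity on a smaller ball. Theorem 1 then gives local existence and uniqueness.

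**Corollary 2.** *Let $a\geq 0$ satisfy (N), let $(g^{ik})$ be real, symmetric and uniformly positive definite, and let all coefficients be in $C_b^\infty(S)$. Then the conclusions of Theorem 1 hold for*
$$\partial_t^2-a\sum g^{ik}\partial_{x_i}\partial_{x_k}+\sum b_i\partial_{x_i}+b_0\partial_t+c$$
*provided $|I|\,\|b_i\|_{I,x}\le M\|\sqrt a\|_{I,x}$ for $1\le i\le n$. In particular, (1) is locally $C^\infty$ well posed in every dimension if $a$ is analytic, or is smooth and vanishes to finite order in $t$.*

We say that $P$ is *well posed near $z_0$* if $z_0$ is interior to a compact truncated cone
$$\Gamma=\{t_1\le t\le t_2,\ |x-x_0|\le R-\Lambda(t-t_1)\}$$
with the following property. For each $f\in C^\infty(\Gamma)$ there is a unique $u\in C^\infty(\Gamma)$ with $Pu=f$ and zero Cauchy data at $t=t_1$. Moreover, $u=0$ for $t\le t'$ whenever $f=0$ for $t\le t'$.

**Theorem 3.** *Suppose that $a\ge0$ and the coefficients of $P$ are analytic near $z_0\in\mathbb R^{1+n}$, and that (R) holds there. Then $P$ is well posed near $z_0$ if and only if (L) holds, with some constant $M$, for all segments $I\times\{x\}$ in some neighbourhood of $z_0$.*

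**Theorem 4.** *Let $g$ be a smooth Riemannian metric near $0\in\mathbb R^2$ with Gauss curvature $\mathcal K\le0$. If $\mathcal K$ does not vanish to infinite order at $0$, then some neighbourhood of $0$ has a $C^\infty$ isometric embedding in $\mathbb R^3$.*

Theorem 4 makes no assumption on the geometry of the zero sets of $\mathcal K$ or its derivatives.

Condition (N) cannot be omitted from Theorem 1, by [CS]. Nor can the lower bound in (R). After a change of variables, the ill-posed operator of Bernardi and Nishitani [BN] is
$$\partial_t^2-(\partial_{x_1}+t\partial_{x_2})^2-x_1^2(1+x_1)\partial_{x_2}^2,$$
which satisfies all the other hypotheses near $0$ with $a=1$. For $m\ge3$ or $n\ge2$, (R) is stronger than the pairwise separation condition of [CO]. On the other hand, we allow the coefficients to depend jointly on $t$ and $x$.

### 1.3. Method

Garetto, Jäh and Ruzhansky [GJR] measure a system with triangular principal part in a graded norm. In that norm the entries below the diagonal are harmless, and the Duhamel correction has norm proportional to the length of the time interval.

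In Lemma 5 we apply an estimate of this kind to the *time jet of the coefficient $a$*, for all gradings at once. It shows that the Taylor polynomial of $a$ is almost constant, at every scale, along any causal curve. Counting zeros then shows that a causal curve meets only boundedly many degeneracies of each scale. No description of the zero set of $a$ is needed, so the dimension plays no role.

We also use the regularisation $a+\delta^2$, as in [CJS], and Nuij's approximation [Nu]. The necessity proof adapts the scaling method of Ivrii and Petkov [IP].

## 2. Degeneracies along a causal curve

For $Y\in\mathbb C^N$ and $0<r\le1$, define the graded norm
$$|Y|_r=\max_{0\le k<N}r^k|Y_k|.$$

**Lemma 5.** *Let $h\in C^N([0,T])$ satisfy $|h^{(N)}|\le M\sum_{k<N}|h^{(k)}|$. Put $Y=(h,h',\dots,h^{(N-1)})$, and let $Q_t$ be the Taylor polynomial of $h$ at $t$ of degree $N-1$. There are $C$ and $0<r_0\le\min(1,T)$, depending only on $N,M,T$, with the following properties.*

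*(a) If $|t'-t|\le r\le1$, then $|Y(t')-Y(t)|_r\le Cr^{-1}|t'-t|\,|Y(t)|_r$.*

*(b) If $t\in I$ and $r=|I|\le r_0$, then $\|h\|_I$, $\|Q_t\|_I$ and $|Y(t)|_r$ are comparable, and $\|h-Q_t\|_I\le Cr\|h\|_I$.*

*(c) For every $I\subset[0,T]$, $|I|\,\|h'\|_I\le C\|h\|_I$.*

*Proof.* We have $Y'=JY+e$, where $J$ is the upper triangular nilpotent Jordan block and $e=(0,\dots,0,h^{(N)})$. For every $r\le1$,
$$|JY|_r\le r^{-1}|Y|_r,\qquad |e|_r\le NM|Y|_r.$$
Gronwall's inequality gives (a). Duhamel's formula then gives
$$|Y(t')-e^{(t'-t)J}Y(t)|_r\le Cr|Y(t)|_r\qquad(|t'-t|\le r).$$
The first component of this inequality is $\|h-Q_t\|_I\le Cr|Y(t)|_r$. By scaling and equivalence of norms on polynomials, $\|Q_t\|_I$ is comparable to $|Y(t)|_r$. This proves (b) for small $r_0$. Part (c) follows from (b), after subdividing $I$ if necessary. ∎

**Lemma 6.** *Given $N\ge2$ and $C_1$, there is $B\geq 1$ with the following property. Let $H$ be an interval of length at most $1/B$. Let $(Q_t)_{t\in H}$ be nonzero polynomials of degree less than $N$ such that*
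$$\|Q_t-Q_{t'}\|_I\le C_1|I|\,\|Q_t\|_I\qquad\text{whenever }t,t'\in I\subset H.\tag{3}$$
*Then, for every $r>0$, the set*
$$\{t\in H:\ Q_t\text{ has a complex zero within distance }r\text{ of }t\}$$
*does not contain $N$ points with mutual distances at least $Br$.*

*Proof.* Suppose there are counterexamples for $B=1,2,\dots$, with points $t_1,\dots,t_N$. We suppress the index $B$. For $E\subset\{1,\dots,N\}$ with $|E|\ge2$, let $d_E$ be the diameter of $\{t_j:j\in E\}$. For $|E|=1$, put $d_E=r$.

We claim that if $i\in E$ and $B$ is large, then $Q_{t_i}$ has at least $|E|$ zeros, counted with multiplicity, within distance $2d_E$ of $t_i$. For $|E|=N$ this is a contradiction.

The claim holds for $|E|=1$. Let $|E|\ge2$, and assume it for smaller sets. It suffices to show that every subsequence has a further subsequence along which the claim holds.

Let $I$ be the convex hull of $\{t_j:j\in E\}$, and let $\phi$ be the increasing affine map with $\phi([0,1])=I$. For $j\in E$, put
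$$q_j=(Q_{t_j}\circ\phi)/\|Q_{t_i}\|_I.$$
Pass to a subsequence along which $q_i\to q\not\equiv0$ and $\phi^{-1}(t_j)\to\zeta_j\in[0,1]$. Since $|I|\le1/B$, (3) shows that **every** $q_j$ tends to the same polynomial $q$.

Partition $E$ according to the value of $\zeta_j$. Both $0$ and $1$ occur, so each class $E'$ is a proper subset of $E$. Also $d_{E'}/d_E\to0$; for a singleton this follows from $r/d_E\le1/B$. By induction, for $j\in E'$ the polynomial $q_j$ has at least $|E'|$ zeros tending to $\zeta_j$. By Hurwitz's theorem, $q$ vanishes at $\zeta_j$ to order at least $|E'|$.

Thus $q$ has at least $|E|$ zeros in $[0,1]$. Hurwitz's theorem, now applied to $q_i$, proves the claim. ∎

For $0<\delta\le1$, put
$$a_\delta=a+\delta^2,\qquad\sigma_\delta=\sqrt{a_\delta},\qquad \mu=\mu_\delta=\max\Big\{1,\ \max_{1\le k<N}\big(|\partial_t^ka|/a_\delta\big)^{1/k}\Big\}.$$
The function $a_\delta$ satisfies (N) with the same constants, and $1\le\mu\le C\delta^{-2}$. Glaeser's inequality $|\nabla_xa|\le C\sqrt a$ gives
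$$|\nabla_x\sigma_\delta|\le C.\tag{4}$$

**Proposition 7.** *Let $x(t)$ be a Lipschitz curve on a subinterval of $[0,T]$, with $|x'(t)|\le\Lambda\sigma_\delta(t,x(t))$ almost everywhere. For $0<r\le1$, the set*
$$\{t:\mu(t,x(t))\ge1/r\}$$
*can be covered by $C$ intervals of length $r$. The constant $C$ depends only on $\Lambda$ and the structural data.*

*Proof.* Let $F_t=a_\delta(\cdot,x(t))$, and let $Q_t$ be the Taylor polynomial of $F_t$ at $t$ of degree $N-1$. Fix an interval $I$ in the domain of the curve with $|I|\le r_0$, and put $w(t)=\|F_t\|_I^{1/2}$.

On $I$ we have $|x'|\le\Lambda w$. Hence (4) gives
$$\big\|\sqrt{F_t}-\sqrt{F_{t'}}\big\|_I\le C\Big|\int_t^{t'}w\Big|,\qquad t,t'\in I.$$
By Gronwall's inequality, $w(t')\le Cw(t)$. It follows that $\|F_t-F_{t'}\|_I\le C|I|\,\|F_t\|_I$. Lemma 5(b) now gives (3).

The case $r=1$ is trivial, so let $r<1$. If $Q_t$ has no zero within distance $Nr$ of $t$, factorising $Q_t$ gives $|Q_t^{(k)}(t)/Q_t(t)|<r^{-k}$ for $1\le k<N$. Thus $\mu(t,x(t))<1/r$.

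Divide the domain into boundedly many intervals $H$ of length at most $\min(r_0,1/B)$. By Lemma 6, in each $H$ a maximal $BNr$-separated subset of the set in question has fewer than $N$ points. This gives the covering. ∎

## 3. The regularised operator

In this section all constants are structural unless indicated otherwise. In particular, they do not depend on $\delta$. For $z=(t,x)\in S$, put
$$U_\varepsilon(z)=\{(t',x')\in S:\ |t'-t|\le\varepsilon/\mu(z),\ |x'-x|\le\varepsilon\sigma_\delta(z)\}.$$

**Lemma 8.** *There is $0<\varepsilon_0\le r_0/2$ such that, for $z'\in U(z):=U_{\varepsilon_0}(z)$,*
$$\tfrac12\le\sigma_\delta(z')/\sigma_\delta(z)\le2,\qquad C^{-1}\le\mu(z')/\mu(z)\le C.$$

*Proof.* Let $r=1/\mu(z)$. The jet $Y$ of $a_\delta(\cdot,x)$ satisfies $|Y(t)|_r=a_\delta(z)$. For small $\varepsilon_0$, Lemma 5(a) and (4) give the first assertion, even on $U_{2\varepsilon_0}(z)$.

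For $z'$ in this larger set, choose $I\subset[0,T]$ of length $2\varepsilon_0r$ containing $t$ and $t'$. Lemma 5(b) gives
$$|I|^k|\partial_t^ka(z')|\le C\|a_\delta\|_{I,x'}\le Ca_\delta(z'),\qquad 1\le k<N.$$
Hence $\mu(z')\le C\mu(z)$. Finally, if $z'\in U(z)$ and $\mu(z')\le\mu(z)$, then $z\in U_{2\varepsilon_0}(z')$. Therefore $\mu(z)\le C\mu(z')$. ∎

For $0<\eta\le1$, let $P_\eta=\sum c^\eta_{j\alpha}D_t^jD_x^\alpha$ be the differential operator with the same lower order terms as $P$ and with principal symbol
$$p_\eta=(1-\eta^2|\xi|^2\partial_\tau^2)^mp.$$

**Lemma 9.** *(a) The roots of $p_\delta$ satisfy (R) with $\sigma_\delta$ in place of $\sigma$ and a constant $M_1=M_1(m,M)\geq 1$.*

*(b) If $0<\eta\le\delta$ and $|\beta|<k_0$, then*
$$|\partial_x^\beta c^\eta_{j\alpha}|\le C\sigma_\delta^{|\alpha|-|\beta|}\mu^{m-j-|\alpha|}.$$
*If also $j+|\alpha|=m$, then $|\partial_t\partial_x^\beta c^\eta_{j\alpha}|\le C\sigma_\delta^{|\alpha|-|\beta|}\mu$.*

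*(c) For $\eta\le\delta$, the operator $P_\delta-P_\eta$ contains only terms with $j+|\alpha|=m$ and $|\alpha|\ge2$. Their coefficients are bounded by $C\delta\sigma_\delta^{|\alpha|-1}$.*

*Proof.* (a) For real $s\ne0$, the operator $1+s\partial_\tau$ preserves real-rootedness. It lowers the multiplicity of every multiple root by one and creates no new multiple roots [Nu].

Take $|\xi|=1$ and rescale $\tau$ by $\sigma_\delta$. The resulting polynomials belong to the compact family
$$(1-\tilde\delta^2\partial_\tau^2)^m\prod_i(\tau-\tilde\tau_i),$$
where $\tilde\sigma,\tilde\delta\ge0$, $\tilde\sigma^2+\tilde\delta^2=1$, $|\tilde\tau_i|\le M\tilde\sigma$ and $|\tilde\tau_i-\tilde\tau_k|\ge\tilde\sigma/M$. Every member has simple real roots, including those with $\tilde\delta=0$. Compactness gives (a).

(b), (c) First consider $c_{j\alpha}$ at $z=(t,x)$. The bounds are trivial for $|\beta|\ge|\alpha|$. Otherwise take $I\ni t$ of length $\varepsilon_0/\mu(z)$. By Lemma 8 and either (L) or (R),
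$$|c_{j\alpha}(t,x')|\le C\sigma_\delta(z)^{|\alpha|}\mu(z)^{m-j-|\alpha|}\qquad\text{for }|x'-x|\le R:=\varepsilon_0\sigma_\delta(z).$$
Now apply, on this ball, the interpolation inequality
$$R^{|\beta|}|\partial^\beta h(x)|\le C\big(\sup|h|+R^{|\alpha|}\sup|\nabla^{|\alpha|}h|\big).$$
The same argument, using (D), treats $\partial_tc_{j\alpha}$.

Finally, $c^\eta_{j\alpha}-c_{j\alpha}$ is a linear combination of terms $\eta^{2l}c_{j+2l,\alpha'}$, with $l\ge1$, $|\alpha'|=|\alpha|-2l$ and $j+|\alpha|=m$. Since $\eta\le\delta\le\sigma_\delta$, (b) and (c) follow. ∎

We use the classical theory of strictly hyperbolic operators [Hö, §23.2]. It shows that $P_\eta$ is well posed in $C_b^\infty$, with propagation speed at most $M_1\sup\sigma_\eta$. It also gives the following estimate.

**Local energy estimate.** Let $\mathcal L=D_s^m+\cdots$ be of order $m$ with smooth coefficients on $[s_1,0]\times\{|y|\le\varepsilon_0\}$, where $|s_1|\le\kappa:=\varepsilon_0/(4M_1)$. Suppose its roots are real, bounded by $M_1|\xi|$, and separated by $|\xi|/M_1$. Put
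$$B_s=\{|y|\le\varepsilon_0/4+M_1|s|\},\qquad E(s)=\sum_{j+|\alpha|<m}\int_{B_s}|D_s^jD_y^\alpha v|^2dy.$$
Then
$$E(s)\le CE(s_1)+C\int_{s_1}^s\int_{B_{s'}}|\mathcal Lv|^2\,dy\,ds'.\tag{5}$$
For a suitable $k_0(m,n)$, the constant depends only on $m,n,M_1,\varepsilon_0$ and on bounds for the $y$-derivatives of order less than $k_0$ of the coefficients and of the first $s$-derivatives of the principal coefficients.

This is the usual global estimate, localised by finite propagation speed. One extends the coefficients as in Section 1.2, extends the Cauchy data from $B_{s_1}$, and cuts off the source outside the cone. Summing (5) over components gives the same constant for vector-valued $v$ of any dimension.

Define the graded energy density by
$$(Wv)^2=\sum_{j+|\alpha|<m}\big|\sigma_\delta^{|\alpha|}\mu^{m-1-j-|\alpha|}D_t^jD_x^\alpha v\big|^2.$$
For $z=(t,x)$, let $\mathcal E(z)$ be the average of $(Wv)^2(t,\cdot)$ over the ball $B(z)$ with centre $x$ and radius $\varepsilon_0\sigma_\delta(z)/(4\mu(z))$.

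**Proposition 10.** *There is a structural $K_0$ with the following property. Suppose $v\in C_b^\infty(S;\mathbb C^d)$ has zero Cauchy data and*
$$|P_\delta v|\le A\,Wv+F$$
*for constants $A,F\ge0$. Then*
$$\sup_S\mathcal E^{1/2}\le Ce^{CA^2}\delta^{-K_0}F.$$
*Neither $K_0$ nor $C$ depends on $A$ or $d$.*

*Proof.* Fix $z_0=(t_0,x_0)$ with $t_0>0$. Write $\sigma_0=\sigma_\delta(z_0)$ and $\mu_0=\mu(z_0)$, and rescale by
$$t=t_0+s/\mu_0,\qquad x=x_0+\sigma_0y/\mu_0.$$
Let $h_0=\min(t_0,\kappa/\mu_0)$ and $s_1=-\mu_0h_0$. The cylinder $[s_1,0]\times\{|y|\le\varepsilon_0\}$ lies in $U(z_0)$. By Lemmas 8 and 9, the operator $\mathcal L=\mu_0^{-m}P_\delta$ satisfies (5) with a structural constant.

The quantity $\tilde E(s)=\int_{B_s}(Wv)^2dy$ is comparable to $\mu_0^{2m-2}E(s)$. Therefore
$$\tilde E(s)\le C\tilde E(s_1)+C\mu_0^{-2}\int_{s_1}^s(A^2\tilde E+F^2)\,ds'.$$
Apply Gronwall's inequality, noting that $\mu_0^{-2}|s_1|\le h_0$. By Lemma 8, the base of the cone is covered by boundedly many balls $B(z')$ centred in it, all of comparable radius. Hence there is a point $z_1=(t_0-h_0,x_1)$ with $|x_1-x_0|\le\varepsilon_0\sigma_0/(2\mu_0)$ and
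$$\mathcal E(z_0)+F^2\le C_*e^{CA^2h_0}\big(\mathcal E(z_1)+F^2\big).$$

Repeat this step. Since $\mu\le C\delta^{-2}$, we obtain points $z_i=(t_i,x_i)$ with $t_k=0$ for some $k$. There $\mathcal E(z_k)=0$, so
$$\mathcal E(z_0)\le C_*^ke^{CA^2T}F^2.$$

It remains to bound $k$. For $i\le k-2$ we have $t_i-t_{i+1}=\kappa/\mu(z_i)$. By Lemma 8, the polygon through $z_0,\dots,z_{k-1}$ satisfies $|x'|\le4M_1\sigma_\delta$.

For an integer $l\ge0$, consider the times $t_i$, $i<k$, with $2^l\le\mu(z_i)<2^{l+1}$. They are $\kappa2^{-l-1}$-separated. By Proposition 7, they lie in $C$ intervals of length $2^{-l}$. So their number is bounded by a structural constant. Only $O(\log(2/\delta))$ values of $l$ occur. Hence $k\le C\log(2/\delta)$, which proves the proposition. ∎

## 4. Proof of Theorem 1 and Corollary 2

Subtracting a polynomial in $t$ reduces the problem to zero Cauchy data.

Fix an integer $q\ge1$ and put $\lambda=X_{q+m}^{1/q}$. This parameter serves only to obtain the tame form of (2). Constants $C$ may now depend on $q$, but not on $\lambda$. Interpolation gives $\|c_{j\alpha}\|_{C^i}\le C\lambda^i$ for $i\le q$. It also gives, for $\eta\le1/\lambda$,
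$$|\partial_x^\beta c^\eta_{j\alpha}|\le C\lambda^{|\beta|-|\alpha|},\qquad|\alpha|\le|\beta|\le q.\tag{6}$$
Define
$$[f]_k=\max_{|\gamma|\le k}\lambda^{-|\gamma|}\sup_S|\partial_x^\gamma f|,\qquad [u]_k^*=\max_{j<m}[D_t^ju]_k.$$

**Step 1: an estimate with remainder.** We show that there is a structural integer $K\ge m$ such that
$$[u]_k^*\le C\delta^{-K}\Big([P_\eta u]_{k+n+L}+\delta^{L/2}[u]^*_{k+n+L+m}\Big).\tag{7}$$
Here $u\in C_b^\infty(S)$ has zero Cauchy data, $0<\eta\le\delta\le\lambda^{-2}$, and $k,L\ge0$ are integers with $k+n+L\le q$. If $\eta=\delta$, the last term can be omitted.

Put $\omega_i=\lambda^{-i}\delta^{(i-k-n)_+/2}$. Then $\lambda\omega_{i+1}\le\omega_i$ and $\delta\omega_i\le\omega_{i+1}$. Let
$$v=(\omega_{|\gamma|}\partial_x^\gamma u)_{|\gamma|\le k+n+L}.$$
We have
$$P_\delta\partial_x^\gamma u=\partial_x^\gamma P_\eta u+(P_\eta\partial_x^\gamma-\partial_x^\gamma P_\eta)u+(P_\delta-P_\eta)\partial_x^\gamma u.$$
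The commutator is a linear combination of terms $(\partial_x^\beta c^\eta_{j\alpha})D_t^j\partial_x^{\alpha+\gamma-\beta}u$, with $0\ne\beta\le\gamma$ and $j<m$. After multiplication by $\omega_{|\gamma|}$, each is bounded by $C\,Wv$:

- If $|\beta|\le|\alpha|$, write $\alpha+\gamma-\beta=\alpha'+\gamma'$ with $|\gamma'|=|\gamma|$. Lemma 9(b) bounds the coefficient by $C\sigma_\delta^{|\alpha'|}\mu^{m-1-j-|\alpha'|}$, which is the weight in $W$.
- If $|\beta|>|\alpha|$, use (6), $\lambda\omega_{i+1}\le\omega_i$ and $\mu\ge1$.

For $|\gamma|<k+n+L$, Lemma 9(c) and $\delta\omega_i\le\omega_{i+1}$ give
$$\omega_{|\gamma|}|(P_\delta-P_\eta)\partial_x^\gamma u|\le C\,Wv.$$
For $|\gamma|=k+n+L$, the left side is at most $C\lambda^m\delta^{L/2}[u]^*_{k+n+L+m}$.

Thus Proposition 10 applies with $A=C$ and
$$F=C\big([P_\eta u]_{k+n+L}+\lambda^m\delta^{L/2}[u]^*_{k+n+L+m}\big).$$
The balls $B(z)$ have bounded radii. The scaled Sobolev inequality on them gives $[u]_k^*\le C\lambda^n\sup\mathcal E^{1/2}$. Since $\lambda\le\delta^{-1/2}$, (7) follows with any integer $K\ge K_0+n+m$.

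**Step 2: reducing the exponent.** Taking $\delta=\eta$ and $L=0$ in (7) gives
$$[u]^*_k\le C\eta^{-K}[P_\eta u]_{k+n}.$$
Now let $\eta\le\lambda^{-4K}$, and use (7) with $\delta=\eta^{1/(2K)}$ and $L=4K^2$. Then $\delta^{L/2}=\eta^K$, so the preceding inequality controls the remainder. With $\ell_0=2n+m+4K^2$, we obtain
$$[u]_k^*\le C\eta^{-1/2}[P_\eta u]_{k+\ell_0},\qquad k+\ell_0\le q.\tag{8}$$

**Step 3: convergence.** Let $u_\eta$ solve $P_\eta u_\eta=f$ with zero data. For $\eta\le\lambda^{-4K}$ and $i\le q$,
$$[(P_\eta-P)w]_i\le C\eta^2\lambda^m[w]^*_{i+m}\le C\eta^{7/4}[w]^*_{i+m}.\tag{9}$$
Given $k$, take $q=k+2\ell_0+m$. Since
$$P_\eta(u_\eta-u_{\eta/2})=(P_{\eta/2}-P_\eta)u_{\eta/2},$$
(9) and two applications of (8) give
$$[u_\eta-u_{\eta/2}]_k^*\le C\eta^{3/4}[f]_q.$$
So the sequence $u_{2^{-i}}$ converges in each of these norms. By the equation, its limit $u$ belongs to $C_b^\infty(S)$ and solves $Pu=f$. It inherits the bound on the propagation speed.

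If $Pu=0$ with zero data, then (8) and (9) give $[u]_0^*=O(\eta^{5/4})$ as $\eta\to0$. This proves uniqueness.

**Step 4: the tame estimate.** Start from the largest dyadic $\eta\le\lambda^{-4K}$, apply (8) to $u_\eta$, and sum the differences in Step 3. This gives $[u]^*_k\le C\lambda^{2K}[f]_q$.

Put $F_q=\max_{i\le q}\lambda^{-i}\|f\|_{C^i}$. Differentiating the equation and using induction on $j$, we get
$$|D_t^j\partial_x^\gamma u|\le C\lambda^{2K+j+|\gamma|}F_q,\qquad j+|\gamma|\le k.$$
Since $k+2K\le q$, interpolation yields
$$\|u\|_{C^k}\le C\lambda^qF_q\le C\big(\|f\|_{C^q}+\lambda^q\|f\|_{C^0}\big).$$
This is (2), with $\ell=2\ell_0+2m$. ∎

*Proof of Corollary 2.* Conditions (R) and (L) are immediate. Condition (D) follows from Lemma 5(c) applied to $a(\cdot,x)$. The last assertion follows by localisation. ∎

## 5. Proof of Theorem 3

### Sufficiency

On a compact box around $z_0$, the function $a$ and each coefficient satisfy an inequality of the form (N). Condition (R) gives $|c_{j\alpha}|\le C\sigma^{|\alpha|}$ for the principal coefficients, so Lemma 5(c) gives (D). Localise and apply Theorem 1 on a short time interval. Uniqueness and causality in $\Gamma$ follow from finite propagation speed, after extending functions from $\Gamma$.

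### Necessity

Suppose $P$ is well posed in $\Gamma$. By the closed graph theorem and causality, there are $C$ and $k_1$ such that
$$|u(t',x)|\le C\|\psi Pu\|_{C^{k_1}}\tag{10}$$
for every $u\in C_c^\infty(\operatorname{int}\Gamma)$ and every smooth $\psi(t)$ equal to $1$ for $t\le t'$.

Suppose that (L) fails for an index $(j_0,\alpha_0)$ on a compact box in $\operatorname{int}\Gamma$. We shall contradict (10).

**Step 1: failure along an analytic arc.** Put
$$b(I,x)=|I|^{m-j_0-|\alpha_0|}\|c_{j_0\alpha_0}\|_{I,x}.$$
For each $\theta\in(0,1)$ there is a segment in the box with $|I|\le\theta$ and $b(I,x)>\theta^{-1-|\alpha_0|}\|\sigma\|_{I,x}^{|\alpha_0|}$. To arrange $|I|\le\theta$, subdivide a segment on which (L) fails by a sufficiently large factor.

Write $I=[t,t+r]$ and $\rho=(\theta b(I,x))^{1/|\alpha_0|}$. Then
$$0<r\le\theta<1,\qquad \rho>0,\qquad \rho^{|\alpha_0|}=\theta b(I,x),\qquad\|\sigma\|_{I,x}\le\theta\rho.\tag{11}$$
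The set of $(t,x,r,\rho,\theta)$ satisfying (11), with the segment in the box, is bounded and subanalytic. Its closure meets $\{\theta=0\}$.

The curve selection lemma [Hi] states that a point in the closure of a subanalytic set is the endpoint of an analytic arc in that set. We may therefore take $t,x,r,\rho,\theta$ to be analytic functions of $\varepsilon$ which satisfy (11) for small $\varepsilon>0$, with $r,\rho,\theta\to0$.

**Step 2: rescaling.** For $Z=(Z_0,Z')\in[0,1]\times\{|Z'|\le1\}$, put
$$g_{j\alpha}(Z,\varepsilon)=r^{m-j-|\alpha|}\rho^{-|\alpha|}c_{j\alpha}(t+rZ_0,\ x+r\rho Z').$$
These are the coefficients of $r^mP$ in the variables $Z$. Each one that is not identically zero has the form $\varepsilon^{-e_{j\alpha}}G_{j\alpha}(Z,\varepsilon)$. Here $e_{j\alpha}\in\mathbb Z$, $G_{j\alpha}$ is analytic, and $G_{j\alpha}(\cdot,0)\not\equiv0$.

Since $\sigma$ is locally Lipschitz in $x$, (11) gives $\sigma\le C\theta\rho$ on this region. Hence $g_{j\alpha}\to0$ when $j+|\alpha|=m$ and $\alpha\ne0$. Also $g_{j0}\to0$ for $j<m$. On the other hand, $\sup|g_{j_0\alpha_0}|\ge1/\theta$. Consequently
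$$\nu=\max_{j+|\alpha|<m}\frac{e_{j\alpha}}{m-j-|\alpha|}>0.$$
After replacing $\varepsilon$ by a power of itself, we may assume that $\nu$ is an integer.

Choose an interior point $Z_*$ with $G_{j\alpha}(Z_*,0)\ne0$ for an index attaining the maximum. Set $Z=Z_*+\varepsilon^\nu w$, where $w=(s,y)$. In these variables, Taylor's formula gives, for every $L$,
$$\mathcal L_\varepsilon:=(\varepsilon^\nu r)^mP=\sum_{k=0}^L\varepsilon^k\mathcal L^{(k)}+\varepsilon^{L+1}\mathcal R_\varepsilon.$$
Each $\mathcal L^{(k)}$ has polynomial coefficients. On $|w|\le\varepsilon^{-1/2}$, the coefficients of $\mathcal R_\varepsilon$ and their derivatives are $O((1+|w|)^{L+1})$. Moreover $\mathcal L^{(0)}=Q(D_s,D_y)$, where
$$Q(\tau,\xi)=\tau^m+\sum_{1\le|\alpha|<m-j}q_{j\alpha}\tau^j\xi^\alpha$$
and not all the constants $q_{j\alpha}$ vanish.

**Step 3: a growing mode.** Let
$$\gamma=\max\{|\alpha|/(m-j):q_{j\alpha}\ne0\}\in(0,1),\qquad Q_*(\tau,\xi)=\lim_{R\to\infty}R^{-\gamma m}Q(R^\gamma\tau,R\xi).$$
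For some real $\xi_0$, the polynomial $Q_*(\cdot,\xi_0)$ has a root $\tau_0\ne0$. By quasi-homogeneity, $e^{i\pi\gamma k}\tau_0$ is a root of $Q_*(\cdot,(-1)^k\xi_0)$ for every integer $k$. Since $0<\gamma<1$, one of these roots has negative imaginary part.

Thus $Q(\cdot,\xi)$ has such a root for $\xi$ in a nonempty open subset of $\mathbb R^n$. Near a point of this set where the number of distinct roots is maximal, the roots are smooth in $\xi$. So on a ball $\Omega$ there is a smooth root with $\operatorname{Im}\tau(\xi)\le-c<0$. Shrinking $\Omega$, we may assume that the order of vanishing $d$ of $Q$ at $\zeta(\xi)=(\tau(\xi),\xi)$ is constant.

The operator $Q(D+\zeta(\xi))$ maps the polynomials of degree at most $l+d$ onto those of degree at most $l$. Indeed, its lowest homogeneous part is surjective between the corresponding spaces of homogeneous polynomials, because its transpose is multiplication by a nonzero polynomial. These surjections have right inverses depending smoothly on $\xi$.

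Starting from $U_0=1$, we can therefore find polynomials $U_k(w;\xi)$ in $w$, smooth in $\xi$, such that
$$\sum_{l=0}^k\mathcal L^{(l)}\big(e^{iw\cdot\zeta(\xi)}U_{k-l}\big)=0\qquad\text{for all }k\ge0.$$

**Step 4: contradiction.** Choose $\varphi\in C_c^\infty(\Omega)$ with integral $1$, and put
$$u_k(w)=\int e^{iw\cdot\zeta(\xi)}U_k(w;\xi)\varphi(\xi)\,d\xi.$$
On $\{s\le1\}$, each $u_k$ decreases rapidly with all its derivatives. This follows from $|e^{is\tau}|\le e^{cs}$ for $s\le0$ and integration by parts in $\xi$.

Let $\chi$ be a cutoff supported in the unit ball and equal to $1$ near $0$. Set
$$u=\chi(\varepsilon^{1/2}w)\sum_{k\le L}\varepsilon^ku_k.$$
Then $u(0)\to1$, while $\mathcal L_\varepsilon u=O(\varepsilon^{L+1})$ in $C^{k_1}(\{s\le1\})$.

In the original variables, $u$ is supported in $\operatorname{int}\Gamma$ for small $\varepsilon$. Apply (10) with a cutoff $\psi$ equal to $1$ for $s\le0$ and to $0$ for $s\ge1$. All scaling factors are comparable to fixed powers of $\varepsilon$. Hence $|u(0)|\le C_L\varepsilon^{L+1-C'}$, with $C'$ independent of $L$. This is impossible for large $L$. ∎

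## 6. Proof of Theorem 4

It suffices to solve the Darboux equation
$$\mathcal F(u):=\frac{\det(\nabla_{ij}u)}{\det g}-\mathcal K(1-|\nabla u|^2)=0$$
with $|\nabla u|<1$. The metric $g-du^2$ is then flat, and its Euclidean coordinates together with $u$ give the embedding (see [HK, §1]). Following Han and Han–Khuri (see [HK, §2]), we invert the linearisation up to a quadratic error.

**Step 1: scaling.** Let $d$ be the order of vanishing of $\mathcal K$ at $0$. Choose coordinates $z=(t,x)$ in which $g(0)$ is Euclidean and $\partial_t^d\mathcal K(0)\ne0$. Replace $g$ by the homothetic metric with coefficients $g_{ij}(\varepsilon z)$.

The new curvature is $-\varepsilon^{d+2}\beta_\varepsilon$, where $\beta_\varepsilon\ge0$. As $\varepsilon\to0$, $\beta_\varepsilon$ converges in $C^\infty$ on compact sets to a polynomial $\beta_0$, and $\partial_t^d\beta_0$ is a nonzero constant. It is enough to solve the equation for one $\varepsilon>0$.

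Let $\mathbb D$ be the closed unit disc, and write $\|\cdot\|_k$ for the norm of $C^k(\mathbb D)$. Put $\mathcal G(w)=\mathcal F(x^2/20+w)$ on $\mathbb D$. Then $\|\mathcal G(0)\|_0\to0$ as $\varepsilon\to0$.

**Step 2: an approximate inverse.** Extend functions from $\mathbb D$ to $[-1,1]\times[-5,5]$ by a fixed linear operator bounded in every $C^k$. Let $u=x^2/20+w$. Assume that $\varepsilon$ and a sufficiently high fixed norm of $w$ are small.

Put $\Phi^{ij}=(\Delta_gu)g^{ij}-\nabla^i\nabla^ju$. The Ricci identity gives $\nabla_i\Phi^{ij}=-\mathcal K\nabla^ju$. Hence, in any coordinates and with $\rho=\sqrt{\det g}$,
$$\mathcal F'(u)v=\rho^{-1}\partial_i(\rho\Phi^{ij}\partial_jv)+3\mathcal K\langle\nabla u,\nabla v\rangle.$$

The component $\Phi^{tt}$ is close to $1/10$, and $\Phi^{tx}$ is close to $0$. Choose $y$ constant along the vector field $\Phi^{tt}\partial_t+\Phi^{tx}\partial_x$, with $y=x$ at $t=0$. The coordinates $(t,y)$ are defined on $[-1,1]\times[-4,4]$, and $\mathbb D\subset\{|y|\le2\}$. In these coordinates,
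$$\Phi^{ty}=0,\qquad\rho^2\Phi^{tt}\Phi^{yy}=\mathcal K(1-|\nabla u|^2)+\mathcal F(u).$$
Therefore
$$\mathcal F'(u)v=\Phi^{tt}\big(v_{tt}-av_{yy}+b_1v_y+b_0v_t\big)+\frac1\rho\,\partial_y\Big(\frac{\mathcal F(u)v_y}{\rho\Phi^{tt}}\Big),\tag{12}$$
where
$$a=-\frac{\mathcal K(1-|\nabla u|^2)}{(\rho\Phi^{tt})^2}\ge0,\qquad|b_1|\le C(a+|a_y|).$$

On $|y|\le3$, Glaeser's inequality gives $|b_1|\le C\sqrt a$. The function $\varepsilon^{-d-2}a$ is close in $C^{d+2}$ to $(100-y^2)\beta_0(t,y)$, so its $d$-th time derivative is bounded away from zero. Condition (N) is unchanged when $a$ is multiplied by a constant. It therefore holds for $a$, with $N=d+2$, uniformly in $\varepsilon$ and $w$.

After localisation in $y$, Corollary 2 solves
$$v_{tt}-av_{yy}+b_1v_y+b_0v_t=f/\Phi^{tt}$$
on $[-1,1]\times[-2,2]$, with zero data at $t=-1$ and uniform structural constants. Let $V(w)f$ be the restriction of $v$ to $\mathbb D$.

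Combine (2) and (12) with the standard tame estimates for products, compositions, flows and inverse diffeomorphisms [Ha, Part II]. We obtain an integer $p\ge2$ and $c_0>0$ such that, for $\|w\|_p\le c_0$ and uniformly for small $\varepsilon$,
$$\begin{aligned}
\|\mathcal G(w)\|_k&\le C_k(1+\|w\|_{k+2}),\\
\|V(w)f\|_k&\le C_k\big(\|f\|_{k+p}+\|w\|_{k+p}\|f\|_p\big),\\
\|\mathcal G'(w)V(w)f-f\|_0&\le C\|\mathcal G(w)\|_1\|V(w)f\|_2.
\end{aligned}\tag{13}$$

**Step 3: Nash–Moser iteration.** Let $S_\theta$ be smoothing operators on $\mathbb D$ satisfying, for $k\ge j$,
$$\|S_\theta h\|_k\le C_{jk}\theta^{k-j}\|h\|_j,\qquad\|h-S_\theta h\|_j\le C_{jk}\theta^{j-k}\|h\|_k.$$
Take $\theta_0\ge2$, $\theta_{i+1}=\theta_i^{3/2}$ and $w_0=0$. Define
$$f_i=\mathcal G(w_i),\qquad h_i=V(w_i)f_i,\qquad w_{i+1}=w_i-S_{\theta_i}h_i.$$
We prove by induction that
$$\|w_i\|_{2p}\le c_0,\qquad\|f_i\|_0\le\theta_i^{-1}.\tag{14}$$
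The constants below do not depend on $i$, $\theta_0$ or $\varepsilon$.

Assume (14) up to index $i$. For $j\le i$ and $k\ge2p$, (13) gives
$$1+\|w_{j+1}\|_k\le C_k\theta_j^{2p}(1+\|w_j\|_k).$$
Since $\prod_{j<i}\theta_j\le\theta_i^2$ and $C_k^i\le C_k'\theta_i$, it follows that
$$\|w_i\|_k+\|f_i\|_k+\|h_i\|_k\le C_k\theta_i^{5p}\qquad\text{for every }k.$$
Interpolation with (14) gives $\|f_i\|_k\le C_k\theta_i^{-9/10}$ for every $k$. Then $\|h_i\|_0\le C\theta_i^{-9/10}$ by (13). A second interpolation gives
$$\|h_i\|_k\le C_k\theta_i^{-4/5}\qquad\text{for every }k.\tag{15}$$

Hence $\|w_{i+1}\|_{2p}\le C\sum_{j\le i}\theta_j^{-4/5}$. By Taylor's formula and (13),
$$\|f_{i+1}\|_0\le C\big(\|f_i\|_1\|h_i\|_2+\theta_i^{-1}\|h_i\|_3+\|h_i\|_2^2\big)\le C\theta_i^{-8/5}.$$
If $\theta_0$ is large, these bounds give (14) at index $i+1$. Fix such a $\theta_0$, and then choose $\varepsilon$ so small that (14) holds at index $0$.

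By (15), $w_i$ converges in $C^\infty(\mathbb D)$ to a function $w$ with $\mathcal G(w)=0$. For small $c_0$, the function $u=x^2/20+w$ satisfies $|\nabla u|<1$. This proves Theorem 4. ∎

## References

[BN] E. Bernardi, T. Nishitani, *On the Cauchy problem for non-effectively hyperbolic operators, the Gevrey 5 well-posedness*, J. Anal. Math. 105 (2008), 197–240.

[CH] T. Chen, Q. Han, *Smooth local solutions to degenerate hyperbolic Monge–Ampère equations*, Ann. PDE 5 (2019).

[CJS] F. Colombini, E. Jannelli, S. Spagnolo, *Well-posedness in the Gevrey classes of the Cauchy problem for a nonstrictly hyperbolic equation with coefficients depending on time*, Ann. Scuola Norm. Sup. Pisa 10 (1983), 291–312.

[CNOP] F. Colombini, T. Nishitani, N. Orrù, L. Pernazza, *Some well-posed Cauchy problem for second order hyperbolic equations with two independent variables*, Osaka J. Math. 48 (2011), 645–673.

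[CO] F. Colombini, N. Orrù, *Well-posedness in $C^\infty$ for some weakly hyperbolic equations*, J. Math. Kyoto Univ. 39 (1999), 399–420.

[CS] F. Colombini, S. Spagnolo, *An example of a weakly hyperbolic Cauchy problem not well posed in $C^\infty$*, Acta Math. 148 (1982), 243–253.

[G] C. Garetto, *On higher order hyperbolic equations with space-dependent coefficients: $C^\infty$ well-posedness and Levi conditions*, arXiv:2206.09377.

[GJR] C. Garetto, C. Jäh, M. Ruzhansky, *Hyperbolic systems with non-diagonalisable principal part and variable multiplicities, II: microlocal analysis*, arXiv, January 2020. Part I: Math. Ann. 372 (2018).

[GR] C. Garetto, M. Ruzhansky, *On weakly hyperbolic equations with analytic principal part*, arXiv:1301.3346.

[H] Q. Han, *Energy estimates for a class of degenerate hyperbolic equations*, Math. Ann. 347 (2010).

[Ha] R. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982), 65–222.

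[HHL1] Q. Han, J.-X. Hong, C.-S. Lin, *Local isometric embedding of surfaces with nonpositive Gaussian curvature*, J. Differential Geom. 63 (2003), 475–520.

[HHL2] Q. Han, J.-X. Hong, C.-S. Lin, *On the Cauchy problem of degenerate hyperbolic equations*, Trans. Amer. Math. Soc. 358 (2006), 4021–4044.

[Hi] H. Hironaka, *Subanalytic sets*, in Number Theory, Algebraic Geometry and Commutative Algebra, Kinokuniya, 1973, 453–493.

[HK] Q. Han, M. Khuri, *On the local isometric embedding in $\mathbb R^3$ of surfaces with Gaussian curvature of mixed sign*, Comm. Anal. Geom. 18 (2010), 649–704.

[HL] Q. Han, Y. Liu, *Degenerate hyperbolic equations with lower degree degeneracy*, Proc. Amer. Math. Soc. 143 (2015), 567–580.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[IP] V. Ivrii, V. Petkov, *Necessary conditions for the Cauchy problem for non-strictly hyperbolic equations to be well-posed*, Russian Math. Surveys 29:5 (1974), 1–70.

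[N1] T. Nishitani, *The Cauchy problem for weakly hyperbolic equations of second order*, Comm. Partial Differential Equations 5 (1980), 1273–1296.

[N2] T. Nishitani, *A necessary and sufficient condition for the hyperbolicity of second order equations with two independent variables*, J. Math. Kyoto Univ. 24 (1984), 91–104.

[Nu] W. Nuij, *A note on hyperbolic polynomials*, Math. Scand. 23 (1968), 69–72.

[O] O. Oleinik, *On the Cauchy problem for weakly hyperbolic equations*, Comm. Pure Appl. Math. 23 (1970), 569–586.

[OA] OpenAI, *A smooth metric with no local isometric immersion into three-space*, preprint, September 2026, github.com/openai/math.

[ST] S. Spagnolo, G. Taglialatela, *The Cauchy problem for properly hyperbolic equations in one space variable*, arXiv:2110.03767.
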